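\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{definition}
\newtheorem*{caseone}{Case 1}
\newtheorem*{casetwo}{Case 2}
\numberwithin{equation}{section}
\newcommand{\OC}{\mathcal{O}}
\newcommand{\MC}{\mathcal{M}}
\newcommand{\BC}{\mathcal{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\can}{\mathrm{can}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title[Jantzen and Andersen filtrations]{Jantzen and Andersen Filtrations for Affine Lie Algebras and Quantum Groups}
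\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a semisimple Lie algebra, K\"ubel showed that the tilting equivalence matches the Jantzen filtration with the Andersen filtration. We extend this to all symmetrizable Kac--Moody algebras, and we determine both filtrations for affine algebras at every non-critical weight. The Jantzen layers are semisimple for every dominant deformation direction, singular ones included. On parabolic Verma modules the Jantzen filtration is the radical filtration, and both filtrations are computed by Kazhdan--Lusztig polynomials. We deduce the corresponding statements for Weyl and tilting modules of quantum groups at roots of unity, whenever the Kazhdan--Lusztig equivalence holds.
\end{abstract}

\maketitle

\section{Introduction}

Let $\g\supset\mathfrak b\supset\h$ be a symmetrizable Kac--Moody algebra with its Borel and Cartan subalgebras. Choose $\gamma\in\h^*$ and put $T=\C[[v]]$. Moving a highest weight from $\mu$ to $\mu+v\gamma$ deforms the Verma module $\Delta(\mu)$ and its dual to modules over $T$, joined by a canonical map
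$$\can:\Delta_T(\mu)\longrightarrow\nabla_T(\mu).$$
The images $J^k\subset\Delta(\mu)$ of the submodules $\can^{-1}(v^k\nabla_T(\mu))$ form the Jantzen filtration. For a deformed tilting module $K$, composition gives a map
$$E:\Hom(\Delta_T(\mu),K)\longrightarrow\Hom(K,\nabla_T(\mu))^*,$$
and divisibility by powers of $v$ defines in the same way the Andersen filtration $E^k$ on $\Hom_\g(\Delta(\mu),K/vK)$.

The tilting functor $t$ turns projective modules into tilting modules. For $\g$ semisimple and $\gamma=\rho$, the main theorem of \cite{K1} implies that $t$ carries one filtration to the other. Theorem \ref{square} proves that theorem for every $\g$, every weight, every deformation algebra and every module with a Verma flag. This step is formal. Our main task is to determine the two filtrations.

Suppose that $\g$ is semisimple or affine and that $\mu$ is not of critical level. The weight may be singular or non-integral, and the level may be positive. In Theorem \ref{main} we prove the following.
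\begin{itemize}
\item For every $\gamma$ in the closed dominant cone, all $J^k/J^{k+1}$ are semisimple.
\item On every parabolic Verma module the Jantzen filtration is the radical filtration. Its layers, and those of the Andersen filtration, are given by parabolic Kazhdan--Lusztig polynomials or their inverses.
\item For regular dominant $\gamma$, embeddings of Verma modules are strict for the Jantzen filtration, up to a shift.
\end{itemize}
In Theorem \ref{quantum} we pass to quantum groups of arbitrary type at roots of unity for which the Kazhdan--Lusztig equivalence holds. The Jantzen filtration of each Weyl module is its radical filtration, and the Andersen filtration of each tilting module is given by antispherical Kazhdan--Lusztig polynomials.

For semisimple $\g$, Jantzen's conjectures \cite{J} were proved by Beilinson and Bernstein \cite{BB}; see \cite{X} for singular parabolic Verma modules. A second proof combines the work of Soergel \cite{S4} and K\"ubel \cite{K1,K2} with Williamson's local Hodge theory \cite{W}, which assumes a regular dominant direction. An example in \cite{W} shows that dominance cannot simply be dropped. Shan \cite{Sh} adapted \cite{BB} to affine type $A$ at negative integral level, and obtained the Jantzen filtration for $v$-Schur algebras. The expected formula for the quantum Andersen filtration goes back to \cite{A,S1}. Belkale and Fakhruddin \cite{BF} have recently listed this formula, and the semisimplicity of the quantum Jantzen layers, as expected but not known.

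The proof has two new ingredients. In Section \ref{pos}, a central element of degree two gives an identity which forces the Hodge--Riemann relations. It carries the positivity of \cite{W} to the walls of the dominant cone and to the Ringel dual. The identity is modelled on Kostant's Laplacian, and the accompanying count of signatures is in the spirit of \cite{Y}. In Section \ref{def} we show that a Casimir element determines the leading term of a deformation, so that only the undeformed Kazhdan--Lusztig equivalence is needed. Centers and deformations of Koszul algebras were related earlier in \cite{BLPPW}.

\section{Preliminaries}

We use split quasi-hereditary algebras over commutative rings, their tilting modules and their Ringel duals as in \cite{R}, together with the graded versions. A graded projective resolution is \emph{linear} if its $j$-th term is generated in degree $j$.

\subsection{Deformed category $\OC$}\label{defO}

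A local deformation algebra is a noetherian local domain $T$ with a homomorphism $\tau:S(\h)\to T$. The main examples are the localization $R$ of $S(\h)$ at $0$, and $\C[[v]]$ with $\tau|_\h=v\gamma$. Let $\OC_T$ be the deformed category of \cite{F}, and let $\MC_T$ consist of the modules with a finite Verma flag.

Let $I$ be a set of simple roots generating a finite group $W_I$, with longest element $w_I$. We call $\mu$ \emph{$I$-dominant} if $\langle\mu,\alpha^\vee\rangle\in\Z_{\ge0}$ for all $\alpha\in I$. We call $\gamma$ \emph{adapted to $I$} if $(\gamma,\alpha)$ is zero for $\alpha\in I$ and a positive real number for the other simple roots. For such $\gamma$ and $T=\C[[v]]$ we have the parabolic versions $\OC^I_T$, $\MC^I_T$, $\Delta^I_T(\mu)$ and $\nabla^I_T(\mu)$. In all cases $\Hom(\Delta^I_T(\mu),\nabla^I_T(\mu))=T\cdot\can$. The other $\Hom$ groups and all $\Ext^1$ groups from standard to costandard modules vanish.

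The Casimir operator acts on $\Delta^I_T(\mu)$ by $|\mu+\rho+v\gamma|^2-|\rho|^2$. If $\nu<\mu$ are $I$-dominant and $|\nu+\rho|^2=|\mu+\rho|^2$, then $\mu-\nu$ is not in the span of $I$. Hence
\begin{equation}\label{cas}
(\mu-\nu,\gamma)>0 .
\end{equation}
It follows that $\can$ is injective on $\Delta^I_T(\mu)$. With $J^\infty=\bigcap_kJ^k$ we get $\Delta^I(\mu)=\Delta(\mu)/J^\infty$, and the Jantzen filtration of $\Delta^I(\mu)$ is the image of that of $\Delta(\mu)$.

\subsection{Blocks and translation functors}

For the rest of this section $\g$ is semisimple or affine. In the affine case we only consider non-critical weights, i.e.\ those $\lam$ for which $\lam+\rho$ has non-zero level. The highest weights of a block form an orbit $W\cdot\lam$ of the integral Weyl group $W$. We can take $\lam$ dominant or antidominant, and its stabilizer $W_\lam$ is finite \cite{KT}.

Let $\preceq$ be the Bruhat order of $W$ if $\lam$ is antidominant, and its opposite if $\lam$ is dominant. An element $x$ is \emph{lowest} if it is $\preceq$-minimal in $xW_\lam$. In terms of the Kazhdan--Lusztig polynomials $P$ and their inverses $Q$, put
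$$d_{x,w}(q)=\begin{cases}q^{\ell(w)-\ell(x)}P_{x,w}(q^{-2})&\text{for dominant }\lam,\\ q^{\ell(x)-\ell(w)}Q_{w,x}(q^{-2})&\text{for antidominant }\lam.\end{cases}$$

Let $X\subset W$ be a finite Bruhat ideal with $XW_\lam=X$. The weights $X\cdot\lam$ define a Serre subcategory of the block if $\lam$ is antidominant, and a Serre quotient if $\lam$ is dominant. We denote this \emph{truncation} by $\OC^X_T$, or by $\OC^{I,X}_T$ in the parabolic case. It is the module category of a split quasi-hereditary $T$-algebra. Its standardly filtered objects are the modules with a Verma flag whose highest weights lie in $X\cdot\lam$.

\begin{thm}[\cite{F}]\label{fiebig}
\begin{enumerate}
\item Let $\tilde\lam$ be non-critical and regular. Suppose that $\lam$ is dominant and $\tilde\lam-\lam$ is dominant integral, or that $\lam$ is antidominant and $\lam-\tilde\lam$ is dominant integral. There are exact biadjoint functors $\theta_{on},\theta_{out}$ between the two blocks of $\MC_R$. We have $\theta_{on}\Delta_R(x\cdot\tilde\lam)\cong\Delta_R(x\cdot\lam)$, and $\theta_{out}\Delta_R(x\cdot\lam)$ is filtered by the $\Delta_R(x'\cdot\tilde\lam)$ with $x'\in xW_\lam$, each occurring once.
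\item Let $\lam$ be regular dominant, let $h_\alpha=(\tau,\alpha)\in R$, and put
$$Z=\Big\{(r_w)\in\prod\nolimits_WR \;\Big|\; r_w\equiv r_{s_\alpha w}\bmod h_\alpha\text{ for all reflections }s_\alpha\in W\Big\}.$$
There is a fully faithful functor from the block of $\MC_R$ to $Z$-modules. It sends $\Delta_R(\lam)$ to the $e$-th factor $R$, and turns the wall-crossing functor $\Theta_s$ into $Z\otimes_{Z^s}(\cdot)$. For $w=s_1\cdots s_n$ reduced, $P_R(w\cdot\lam)$ is the indecomposable summand of $\Theta_{s_n}\cdots\Theta_{s_1}\Delta_R(\lam)$ which occurs for no shorter word.
\item The undeformed block depends only on the Coxeter system $W$, on $W_\lam$, and on whether $\lam$ is dominant or antidominant. Embeddings between its Verma modules are unique up to scalars.
\end{enumerate}
\end{thm}

\subsection{Gradings}

\begin{thm}[\cite{BGS,Ba,M,SVV}]\label{koszul}
The basic algebra of $\OC^{I,X}_\C$ has a Koszul grading for which its left and right standard modules have linear resolutions. The induced grading on its Ringel dual has the same properties. For regular $\lam$ and $I=\emptyset$, the graded multiplicity of $L(w\cdot\lam)$ in $\Delta(x\cdot\lam)$ is $d_{x,w}(q)$.
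\end{thm}

The references treat integral blocks of semisimple and untwisted affine algebras. By Theorem \ref{fiebig}(3), any other block is equivalent to a tensor product of such blocks, compatibly with the parabolic subcategories. The properties pass to smaller truncations. For the regular case see also \cite{RV}.

Let $V$ be the real representation of $W$ denoted $\h^*$ in \cite{W}. Its simple roots $\alpha_s$ are linearly independent, as are its simple coroots, and $\langle\alpha_s,\alpha_{s'}^\vee\rangle=-2\cos(\pi/m_{ss'})$. Put $S=S(V)$, with $V$ in degree $2$. Let $B_w$ be the indecomposable self-dual Soergel bimodules and set
$$A=\End\Big(\bigoplus\nolimits_{w\in X}B_w\Big).$$
This is a graded algebra over $S$ acting from the left, with idempotents $e_w$.

\begin{thm}[\cite{S3,EW,LW,W}]\label{soergel}
\begin{enumerate}
\item The algebra $A$ is split quasi-hereditary for the opposite Bruhat order. For a standard module $\Delta(x)$, the space $e_w\Delta(x)$ is the costalk of $B_w$ at $x$, of graded rank $q^{\ell(w)-\ell(x)}P_{x,w}(q^{-2})$. Minimal Rouquier complexes give linear resolutions of the $\Delta(x)$.
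\item Taking adjoints for the intersection forms is an anti-involution of $A$. The local intersection forms, normalized to be $1$ on the generator, make up the invariant form on $\Delta(x)$. At any $\gamma_0\in V^*$ which is positive on the simple roots, this form has signature $P_{x,w}(-1)$ on $e_w\Delta(x)$.
\end{enumerate}
\end{thm}

The signature formula is a consequence of \cite[Theorem 1.2]{W}. By (1) and \cite{ADL}, the algebra $A/VA$ is Koszul. Koszul gradings are unique \cite[2.5.2]{BGS}, so the next lemma shows that this grading is the one in Theorem \ref{koszul}.

The form on the root lattice of $\g$ is positive semidefinite. Hence the angle between two simple roots of the integral root system is $\pi-\pi/m_{ss'}$, also when $m_{ss'}=\infty$. Define a linear map $\phi:V\to\h$ by sending $\alpha_s$ to $h_\alpha/|\alpha|$, where $s=s_\alpha$, and a complement of the span of the roots to $0$. Then $\phi$ sends every positive root to a positive multiple of the corresponding $h_\beta$.

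\begin{lemma}\label{compare}
For regular dominant $\lam$ we have $\End(\bigoplus_{w\in X}P_R(w\cdot\lam))\cong A\otimes_SR$, where $S\to R$ is induced by $\phi$.
\end{lemma}

\begin{proof}
The rule $u\mapsto(\phi(wu))_w$ defines a homomorphism $S\to Z$. The ring $Z$ is free over $Z^s$, with basis $1$ and the image of $\alpha_s$. So base change along $\phi$ turns Bott--Samelson bimodules into the $Z$-modules of Theorem \ref{fiebig}(2).

It remains to compare homomorphisms. On both sides wall-crossing is self-adjoint, with adjunctions given by the same divided difference operator. We may therefore assume that the target is the rank one module supported at $e$. The homomorphisms then form the dual of the stalk at $e$, i.e.\ of the largest torsion-free quotient supported there. This stalk is free and $\phi$ kills no root, so the stalk commutes with base change. Finally, $\End(B_w)\otimes_SR$ is local, so $B_w$ remains indecomposable.
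\end{proof}

\section{Tilting modules and tilting equivalence}

In this section $\g$ is any symmetrizable Kac--Moody algebra. Either $I=\emptyset$ and $T$ is arbitrary, or $T=\C[[v]]$ and $\gamma$ is adapted to $I$. We omit the superscript $I$. Let $\overline T$ be $T$ with $\tau|_\h$ replaced by its negative, and put $\mu'=-w_I(\mu+\rho)-\rho$.

\begin{thm}[{\cite[Section 2]{S2}}, \cite{F}]
There is a $T$-linear contravariant equivalence $t:\MC_T\to\MC_{\overline T}$ which preserves short exact sequences and satisfies $t\Delta_T(\mu)\cong\Delta_{\overline T}(\mu')$.
\end{thm}

The case $I=\emptyset$ is stated in \cite{F}. The theorem in \cite{S2} allows induction from any finite-dimensional module over the Levi subalgebra. It thus applies over each $T/v^nT$, and the parabolic case follows in the limit. For $T=\C[[v]]$ we identify $\overline T$ with $T$ by $v\mapsto-v$, which changes none of our filtrations.

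By a tilting module we mean $tP$, for $P$ projective in a truncation $\OC_T^{\le\nu}$ by an upper bound on the weights. In finite type and at negative level these include the usual tilting modules. At positive level they are finite truncations of the tilting modules of \cite{S2}.

\begin{thm}\label{square}
For every $M\in\MC_T$ and every $\mu$ there is an isomorphism $L$, natural in $M$, such that the square
$$\begin{CD}
\Hom(M,\Delta_T(\mu)) @>J>> \Hom(M,\nabla_T(\mu))\\
@VtVV @VVLV\\
\Hom(\Delta_{\overline T}(\mu'),tM) @>E>> \Hom(tM,\nabla_{\overline T}(\mu'))^*
\end{CD}$$
commutes. Here $J$ is composition with $\can$.
\end{thm}

\begin{proof}
Let $M_>\subset M_\ge$ be the submodules generated by the weight spaces of weights $>\mu$ and $\ge\mu$. Then $M_0=M_\ge/M_>$ is a direct sum of copies of $\Delta_T(\mu)$. The modules $M_>$ and $M/M_\ge$ have Verma flags in which $\mu$ does not occur. The functor $\Hom(\cdot,\nabla_T(\mu))$ is exact on $\MC_T$ and kills all other Verma modules. Hence
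$$\Hom(M,\nabla_T(\mu))=\Hom(M_0,\nabla_T(\mu))\cong\Hom(M_0,\Delta_T(\mu)).$$
The module $tM_0$ is a quotient of $t(M/M_>)\subset tM$. The same argument gives
$$\Hom(tM,\nabla_{\overline T}(\mu'))^*=\Hom(tM_0,\nabla_{\overline T}(\mu'))^*\cong\Hom(\Delta_{\overline T}(\mu'),tM_0).$$
Define $L$ by applying $t$ to the right-hand sides. A map $f:M\to\Delta_T(\mu)$ vanishes on $M_>$ and so induces a map $f_0$ on $M_0$. Under our identifications $J(f)=f_0$ and $E(tf)=tf_0$.
\end{proof}

\begin{cor}\label{match}
Let $T=\C[[v]]$, and let $P$ be a finitely generated projective in a truncation containing $\Delta_T(\mu)$. Modulo $v$, the functor $t$ identifies $\Hom(P,J^k\Delta(\mu))$ with the $k$-th step $E^k$ of the Andersen filtration on $\Hom(\Delta(\mu'),tP)$.
\end{cor}

\begin{proof}
The isomorphism $L$ preserves divisibility by $v^k$, and $\Hom(P,\cdot)$ is exact.
\end{proof}

\section{Polarized standard modules}\label{pos}

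Let $V$ be any finite-dimensional real vector space in degree $2$, and let $S=S(V)$. Let $(X,\preceq)$ be a finite poset with a function $\ell:X\to\Z$. Write $\ell(x,y)=\ell(x)-\ell(y)$, and $\eps(n)=(-1)^{n/2}$ for even $n$. We consider a graded split quasi-hereditary $S$-algebra $A$ with poset $X$ and the following properties.
\begin{enumerate}
\item[(A1)] $A_{<0}=0$, $A_0=\bigoplus_x\R e_x$, and $e_xA_ke_y=0$ unless $k\equiv\ell(x,y)\bmod2$.
\item[(A2)] There is a graded $S$-linear anti-involution $*$ fixing each $e_x$.
\item[(A3)] The standard modules $\Delta(x)$ have linear resolutions.
\item[(A4)] There is a central element $z=z^*\in A_2$, acting on $\Delta(x)$ by $z_x\in V$, and there is $\gamma_0\in V^*$ with $\gamma_0(z_x-z_y)>0$ for all $y\prec x$.
\end{enumerate}
The module $\Delta(x)$ has a unique invariant symmetric form $\langle\ ,\ \rangle$ with value $1$ on its generator. Given $\gamma\in V^*$, specialize $\Delta(x)$ at $\gamma$ and divide by the radical of the form. Call the result $U$ and put $U_w=e_wU$. Let $F_kU$ be the image of the elements of degree at most $k$.

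\begin{definition}
The pair $(x,w)$ is \emph{polarized at $\gamma$} if there is an orthogonal decomposition $U_w=\bigoplus_kU^k_w$, over $k\equiv\ell(x,w)\bmod2$, such that $F_kU_w=\bigoplus_{j\le k}U^j_w$ and $U^k_w$ is $\eps(\ell(x,w)-k)$-definite.
\end{definition}

Our last assumption concerns only total signatures.
\begin{enumerate}
\item[(A5)] Let $y\prec x$ with $\ell(x,y)$ odd, and suppose that all other pairs in the interval $[y,x]$ are polarized at $\gamma_0$. If $e_y\Delta(x)$ has graded rank $\sum r_kq^k$, then its signature at $\gamma_0$ is $\sum_k\eps(\ell(x,y)-k)r_k$.
\end{enumerate}

\subsection{Two identities}

Fix $y$ and put $\zeta=z-z_y$. The right standard module of $y$ has a linear resolution
$$\cdots\xrightarrow{d_3}P_2\xrightarrow{d_2}P_1\xrightarrow{d_1}e_yA .$$
Each $P_j$ is a sum of shifts of modules $e_wA$ with $w\succ y$ and $\ell(w,y)\equiv j\bmod 2$. We regard elements of $P_j$ as columns, and $d_j$ as a matrix with entries in $A_1$. The entries of the row $d_1$ form a basis of $\bigoplus_{w\succ y}e_yA_1e_w$. On matrices, $*$ includes transposition. A matrix with entries in $A_0$ is called \emph{scalar}; it has one diagonal block for each $w$.

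\begin{lemma}\label{ident}
There are symmetric scalar matrices $\Phi$ and $\Psi$ with
$$\zeta e_y=d_1\Phi d_1^*,\qquad \zeta\Phi-\Phi d_1^*d_1\Phi=d_2\Psi d_2^* .$$
\end{lemma}

\begin{proof}
The element $\zeta e_y$ vanishes in the standard module. So it equals $d_1\eta$ for a column $\eta$ with entries in $A_1e_y$. Such a column has the form $\Phi d_1^*$ with $\Phi$ scalar. Since $\zeta^*=\zeta$, we may symmetrize $\Phi$.

Put $\Theta=\zeta\Phi-\Phi d_1^*d_1\Phi$. Then $\Theta^*=\Theta$ and $d_1\Theta=0$. Hence $\Theta=d_2h$, where $h$ has entries in $A_1$. From $\Theta d_1^*=0$ we get $d_2hd_1^*=0$. Thus $hd_1^*=d_3\eta'$, and as before $\eta'=\chi d_1^*$ with $\chi$ scalar. After replacing $h$ by $h-d_3\chi$ we have $hd_1^*=0$, i.e.\ $d_1h^*=0$. Therefore $h^*=d_2\Psi^*$ with $\Psi$ scalar. This gives $\Theta=d_2\Psi d_2^*$, and we symmetrize $\Psi$.
\end{proof}

Fix such matrices for every $y$. They do not depend on $\gamma$. Call the block $\Phi_{w,y}$ \emph{good} if it is $\eps(\ell(w,y)-1)$-definite, and $\Psi_{w,y}$ \emph{good} if it is $\eps(\ell(w,y)-2)$-definite. Empty blocks are good.

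Now fix $x\succ y$ and $\gamma$. Put $n=\ell(x,y)$ and $c=\gamma(z_x-z_y)$. Let $H_j=P_j\otimes_AU$ be the space of columns with entries in the $U_w$, filtered entrywise. Define forms $[a,a']=\langle a,\Phi a'\rangle$ on $H_1$ and $[b,b']=\langle b,\Psi b'\rangle$ on $H_2$. For $\partial=d_1\Phi:H_1\to U_y$, Lemma \ref{ident} gives
\begin{equation}\label{lap}
\partial d_1^*=c,\qquad \langle\partial a,\partial a'\rangle=c\,[a,a']-[d_2^*a,d_2^*a'] .
\end{equation}

The complex $P_\bullet\otimes_A\Delta(x)$ is exact, because $x\ne y$. It is a bounded complex of graded free $S$-modules, so it splits. In particular $F_{k+1}U_y=d_1F_kH_1$.

At $\gamma_0$ the radical of the form on $\Delta(x)$ is zero. Indeed, a vector of maximal weight $y\ne x$ in the radical would be killed by $d_1^*$, hence by $c>0$. So at $\gamma_0$ the complex $H_\bullet$ is \emph{strictly exact}: each cycle in $F_kH_j$ is the boundary of an element of $F_{k-1}H_{j+1}$.

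Suppose that $(x,w)$ is polarized for all $w\succ y$. Let $H^k_j$ consist of the columns with entries in the spaces $U^k_w$. These subspaces are mutually orthogonal, and $H_j^0$ is the part with $w=x$. If the blocks involved are good, then
\begin{equation}\label{sign}
H^k_j\text{ is }\eps(n-j-k)\text{-definite.}
\end{equation}
An element of $A_1$ and its adjoint both raise the filtration by at most one. By orthogonality and parity it follows that $d_2^*H^k_1\subset H_2^{k-1}\oplus H_2^{k+1}$. For $k\equiv n-1\bmod 2$ put
$$N^k=\{a\in H_1^k\mid d_2^*a\in H_2^{k+1}\},\qquad Y^{k+1}=\partial N^k .$$

\begin{lemma}\label{key}
In this situation assume that $c\ge0$, and that all $\Phi_{w,y}$ and $\Psi_{w,y}$ with $w\preceq x$ are good, except possibly $\Phi_{x,y}$. Then the spaces $Y^{k+1}$ are mutually orthogonal. For $k\ge1$, the space $Y^{k+1}$ is $\eps(n-k-1)$-semidefinite, it is definite if $c>0$, and
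$$F_{k+1}U_y=Y^{k+1}+F_{k-1}U_y .$$
If $\Phi_{x,y}$ is good as well, then $(x,y)$ is polarized.
\end{lemma}

\begin{proof}
Orthogonality is immediate from \eqref{lap}. By \eqref{sign}, the spaces $H_1^k$ and $H_2^{k+1}$ have opposite signs. So for $a\in N^k$ both $c[a,a]$ and $-[d_2^*a,d_2^*a]$ have the sign $\eps(n-1-k)$ or vanish, and the first is non-zero if $c>0$ and $a\neq0$.

For $b\in H_2^{k-1}$ define $p(b)\in H_1^k$ by requiring $\Phi\,p(b)$ to be the $H_1^k$-component of $d_2\Psi b$. Then $[a,p(b)]=[d_2^*a,b]$ for $a\in H_1^k$. This gives an orthogonal decomposition
\begin{equation}\label{split}
H_1^k=N^k\oplus p(H_2^{k-1}).
\end{equation}
We have $d_2\Psi b-\Phi\,p(b)\in F_{k-2}H_1$ and $d_1d_2=0$. Hence $\partial p(b)\in F_{k-1}U_y$. Since $F_{k+1}U_y=\partial H_1^k+F_{k-1}U_y$, the formula for $F_{k+1}U_y$ follows.

If $\Phi_{x,y}$ is good, the argument applies to $k=0$ too. Then the non-degenerate space $U_y$ is the sum of the mutually orthogonal semidefinite subspaces $Y^k$. So these are definite and their sum is direct.
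\end{proof}

\subsection{The Hodge--Riemann relations}

\begin{thm}\label{HR}
Assume (A1)--(A5). Let $x\in X$ and $\gamma\in V^*$ satisfy $\gamma(z_x-z_y)\ge0$ for all $y\prec x$. Then all pairs $(x,y)$ are polarized at $\gamma$. Let $J^\bullet$ be the Jantzen filtration of $\Delta(x)/V\Delta(x)$ in the direction $\gamma$. Then $J^\infty$ is a graded submodule, and $J^k/J^\infty$ is the part of degree $\ge k$ of the quotient by $J^\infty$.
\end{thm}

\begin{proof}
We first work at $\gamma_0$. We show by induction on the size of $[y,x]$ that $(x,y)$ is polarized and that $\Phi_{x,y}$ and $\Psi_{x,y}$ are good. The pairs $(x,x)$ are clearly polarized.

\begin{caseone}
Let $n$ be even. Then $\Phi_{x,y}$ is empty. For $0\ne b\in H_2^0$ put $a=\Phi^{-1}d_2b\in H_1^1$. Strict exactness gives $a\ne0$, and clearly $\partial a=0$. Write $d_2^*a=a^0+a^2$ with $a^k\in H_2^k$. By \eqref{lap},
$$[a^0,a^0]=c[a,a]-[a^2,a^2].$$
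By induction and \eqref{sign}, the right side is non-zero of sign $\eps(n-2)$. So the linear map $b\mapsto a^0$ is an automorphism of $H^0_2$, and $\Psi_{x,y}$ is good. By Lemma \ref{key}, the pair $(x,y)$ is polarized.
\end{caseone}

\begin{casetwo}
Let $n$ be odd. Then $\Psi_{x,y}$ is empty, and Lemma \ref{key} describes $Y^3,Y^5,\dots$. We claim that these spaces are orthogonal to $F_1U_y$.

For $m\in F_1U_y$ write $d_1^*m=m^0+m^2$ with $m^k\in H_1^k$. Then
$$d_1\Phi m^2=cm-\partial m^0\in F_1U_y=d_1H_1^0 .$$
By strict exactness, $\Phi m^2$ is the $H_1^2$-component of an element of $d_2H_2^1$. This means that $m^2\in p(H_2^1)$, so $m^2$ is orthogonal to $N^2$ by \eqref{split}. Hence $\langle m,\partial a\rangle=[m^0+m^2,a]=0$ for all $a\in N^k$ with $k\ge2$. This proves the claim.

We now have an orthogonal decomposition $U_y=F_1U_y\oplus Y^3\oplus Y^5\oplus\cdots$, with $\dim Y^k=r_k$. Each $Y^k$ contributes $\eps(n-k)r_k$ to the signature. By (A5), the space $F_1U_y$ has signature $\eps(n-1)r_1$. It is therefore definite, and $(x,y)$ is polarized. Finally,
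$$[m^0,m^0]=c\langle m,m\rangle-[m^2,m^2]$$
is non-zero of sign $\eps(n-1)$ for $m\ne0$. So $m\mapsto m^0$ is injective. It is bijective because $\dim H_1^0=r_1$. Thus $\Phi_{x,y}$ is good.
\end{casetwo}

All blocks are now known to be good. For the given $\gamma$, Lemma \ref{key} and descending induction on $y$ show that every $(x,y)$ is polarized.

Let $M$ be the quotient of $\Delta(x)\otimes_S\R[v]$ by the radical of its form, where $V\to\R v$ is given by $\gamma$. This is a graded free $\R[v]$-module whose fibre at $v=1$ is $U$. Orthogonal bases of the $U_w^k$ lift to a homogeneous basis $(m_i)$ of $M$ with $\langle m_i,m_j\rangle=\pm\delta_{ij}v^{\deg m_i}$. The assertions on $J^\bullet$ follow.
\end{proof}

\subsection{The Ringel dual}

Let $K(x)$ be the indecomposable graded tilting $A$-module with $e_xK(x)=S$, and put $K=\bigoplus_xK(x)$. The algebra $A^\vee=\End_A(K)$ is split quasi-hereditary for the opposite order. Its standard modules are the $\Hom_A(\Delta(w),K)$.

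\begin{prop}\label{ringel}
Let $A$ satisfy (A1)--(A5). Suppose that $A^\vee_{<0}=0$, that $A^\vee_0=\bigoplus_x\R e_x$, and that $A^\vee$ satisfies (A3). Then $A^\vee$ satisfies (A1)--(A5) with the data $-\ell$, $z$ and $-\gamma_0$.
\end{prop}

\begin{proof}
Since $K(x)$ is indecomposable, $e_yK(x)$ lives in degrees congruent to $\ell(x,y)$ modulo $2$. This gives (A1). The module $K(x)$ is self-dual, so it has a perfect invariant form with value $1$ on the generator of $e_xK(x)$. Its symmetrization is still perfect, because an endomorphism of degree zero which is non-zero on $e_xK(x)$ is invertible. Adjoints for these symmetric forms give (A2), and (A4) is clear. The form on $\Hom_A(\Delta(w),K)$ is obtained by evaluating on the generator of $\Delta(w)$.

It remains to prove (A5). Let $h_{w,y}$ and $\sigma_{w,y}$ be the graded rank and the signature at $\gamma_0$ of $e_y\Delta(w)$. Let $h^\vee_{w,x}$ and $\sigma^\vee_{w,x}$ be the same data for $\Hom_A(\Delta(w),K(x))$. With $i=\sqrt{-1}$, Theorem \ref{HR} gives $\sigma_{w,y}=i^{\ell(w,y)}h_{w,y}(-i)$. Passing to $-\gamma_0$ multiplies $\sigma^\vee_{w,x}$ by $(-1)^{\ell(x,w)}$. The signature required for $A^\vee$ is therefore expressed by
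\begin{equation}\label{want}
\sigma^\vee_{w,x}=i^{\ell(x,w)}h^\vee_{w,x}(i).
\end{equation}
We may assume this for $y\prec w\preceq x$, with $\ell(x,y)$ odd, and we must prove it for $w=y$.

The free module $e_yK(x)$ has a perfect form and only odd degrees. At $0\in V^*$ the form pairs degree $k$ with degree $-k$, so it has signature zero. By continuity it has signature zero at $\gamma_0$. Moreover, the graded rank
$$r(q)=\sum\nolimits_wh_{w,y}(q^{-1})h^\vee_{w,x}(q)$$
of $e_yK(x)$ is odd and satisfies $r(q)=r(q^{-1})$. Hence $r(i)=0$.

At $\gamma_0$ all standard modules are simple, so $A$ is semisimple. There $K(x)$ is the orthogonal sum of the spaces $\Delta(w)\otimes\Hom_A(\Delta(w),K(x))$, each with the product form. We obtain
$$\sum\nolimits_w\sigma_{w,y}\,\sigma^\vee_{w,x}=0=i^{\ell(x,y)}r(i)=\sum\nolimits_w\sigma_{w,y}\,i^{\ell(x,w)}h^\vee_{w,x}(i).$$
The terms with $w\ne y$ agree, and $\sigma_{y,y}=1$. This proves \eqref{want} for $w=y$.
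\end{proof}

\section{Deformations of Koszul algebras}\label{def}

Let $T=\C[[v]]$. Let $B$ be a basic quasi-hereditary $\C$-algebra with poset $X$ and with an anti-automorphism fixing the idempotents $e_x$. Assume that $B$ has a Koszul grading for which the left and right standard modules have linear resolutions.

A \emph{Casimir deformation} of $B$ is a split quasi-hereditary $T$-algebra $\BC$ with $\BC/v\BC=B$, together with a central element $z$. We require that $z$ acts on $\Delta_T(x)$ by some $z_x\in vT$, and that the coefficient $c(x,y)$ of $v$ in $z_x-z_y$ is non-zero for $y\prec x$.

\begin{prop}\label{rigid}
Let $(\BC,z)$ be a Casimir deformation and let $x\in X$.
\begin{enumerate}
\item If the Jantzen layers of $\Delta(x)$ are semisimple, then $J^k=\rad^k\Delta(x)$ for all $k$.
\item Whether this holds depends only on $B$, on $z\bmod v$, and on the numbers $c(\cdot,\cdot)$.
\end{enumerate}
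\end{prop}

\begin{proof}
We may pass to a quotient and assume that $x$ is the greatest element of $X$. Then $\Delta_T(x)=\BC e_x$, and the Jantzen filtration comes from the multiplication $e_x\BC\times\BC e_x\to e_x\BC e_x=T$.

Lift the idempotents and the arrows of $B$ to $\BC$, and choose paths $b_i$ forming a basis of $B$. Filter $\BC$ decreasingly by giving arrows degree $1$ and $v$ degree $2$. The relations of $B$ are quadratic and lie in $v\BC$. So a path of length $m$ is a combination of the $b_i$ of length $m$, plus $v$ times a $T$-combination of paths of length at least $m-2$. By induction on $m$, the $m$-th filtration step is spanned over $T$ by the $v^jb_i$ with $2j+\deg b_i\ge m$. Thus $\gr\BC$ is free over $\C[v]$, with reduction $B$.

The same argument applies to the quotients of $\BC$ attached to order ideals. Hence the standard modules of $\gr\BC$ are free over $\C[v]$ and reduce to those of $B$. Their minimal resolutions reduce to the linear resolutions over $B$, and are therefore given by the same matrices of arrows. The quiver of $B$ has no loops, so $z$ lies in the second filtration step. We denote its symbol by $z$ as well.

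For $y\prec x$ let $d_1,d_2$ be the first matrices in the resolution of the right standard module. Let $f_1,f_2$ be those for the left standard module, so that $f_1$ is a column and $f_2f_1=0$. As in Lemma \ref{ident}, we have $(z-z_y)e_y=d_1\Phi f_1$ in $\gr\BC$ for a scalar matrix $\Phi$. Any $\Phi$ which satisfies this equation modulo $v$ satisfies it exactly, since the error lies in $\C ve_y$ and kills $\Delta(y)$. Put $M=(\gr\BC)e_x$. On $e_yM$ we get
\begin{equation}\label{casimir}
d_1\Phi f_1=c(x,y)\,v .
\end{equation}

Let $G$ be the matrix of the Jantzen pairing in the bases of paths, ordered by length. Put $u=v^{1/2}$ and $D=\mathrm{diag}(u^{\deg b_i})$. Then $G=D\tilde GD$, where $\tilde G$ has entries in $\C[[u]]$. The reduction $G^0$ of $\tilde G$ is the matrix of the pairing for $\gr\BC$ at $v=1$. By \eqref{casimir}, $f_1$ is injective on each $e_yM$. So every non-zero vector of $M$ can be raised to a non-zero vector of $e_xM$, and $G^0$ is invertible. Therefore
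$$\sum_{k\ge1}\dim J^k=\mathrm{ord}_v\det G=\sum_{k\ge1}\dim\rad^k\Delta(x).$$
If the layers are semisimple, then $\rad^k\Delta(x)\subset J^k$, and (1) follows.

Next we claim that $J^\bullet=\rad^\bullet\Delta(x)$ if and only if, for each $k$, the block $G^0_{\le k}$ indexed by the paths of length at most $k$ is invertible. If these blocks are invertible, then $\tilde G$ is a product of a lower unitriangular, a diagonal and an upper unitriangular block matrix. Conjugating by $D^{\pm1}$ makes the outer factors congruent to $1$ modulo $u$. So $J^k$ is spanned by the paths of length at least $k$. Conversely, suppose that the filtrations agree. The elementary divisors of $G$ are then the $v^{\deg b_i}$. Hence some minor of the size of $G^0_{\le k}$ has order $\sum_{\deg b_i\le k}\deg b_i$. Only the leading minor can have such a small order, so $G^0_{\le k}$ is invertible.

To prove (2) it now suffices to show that $M$, with the action of all arrows, is determined by the stated data. We construct it weight by weight, starting from $e_xM=\C[v]$. Suppose that it is known on an upward closed subset of $X$, and let $y$ be maximal in the complement. The space $e_yM$ is the cokernel of $d_2$, which involves only weights $w\succ y$. This determines $e_yM$ and the action of $d_1$.

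Let $f_1$ and $f_1'$ be the actions of the upward arrows for two deformations with the same data. Both are killed by $f_2$, and both satisfy \eqref{casimir}. The group $\Ext^1(\Delta(y),M)$ is killed by $z_x-z_y$, so $\ker f_2=\operatorname{im}f_1$ after inverting $v$. For $m\in e_yM$ we can thus write $(f_1-f_1')m=f_1m_1$. Applying $d_1\Phi$ gives $c(x,y)vm_1=0$. Hence $f_1=f_1'$.
\end{proof}

\section{The Jantzen and Andersen filtrations}

\subsection{Affine Lie algebras}

Let $\g$ be semisimple or affine. Let $\lam$ be a non-critical weight which is dominant or antidominant. Every non-critical weight is of the form $x\cdot\lam$ for such a $\lam$ and a lowest $x$. The radical of a module is its smallest submodule with semisimple quotient.

\begin{thm}\label{main}
Let $x,w\in W$ be lowest.
\begin{enumerate}
\item If $(\gamma,\alpha)\in\R_{\ge0}$ for all simple roots $\alpha$, then every Jantzen layer of $\Delta(x\cdot\lam)$ is semisimple.
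\item Let $\gamma$ be adapted to $I$, and let $x\cdot\lam$ and $w\cdot\lam$ be $I$-dominant. The Jantzen filtration of $\Delta^I(x\cdot\lam)$ is its radical filtration, and
$$\sum_k[J^k/J^{k+1}:L(w\cdot\lam)]\,q^k=\sum_{y\in W_I}(-q)^{\ell(y)}d_{yx,w}(q).$$
The same polynomial equals $\sum_k\dim(E^k/E^{k+1})q^k$ for the Andersen filtration on $\Hom(\Delta^I((x\cdot\lam)'),tP)$. Here $P$ is the projective cover of $L(w\cdot\lam)$ in a sufficiently large truncation of $\OC^I$.
\item If $\gamma$ is adapted to $\emptyset$ and $\Delta(w\cdot\lam)\subset\Delta(x\cdot\lam)$, then
$$\Delta(w\cdot\lam)\cap J^k\Delta(x\cdot\lam)=J^{k-|\ell(x)-\ell(w)|}\Delta(w\cdot\lam).$$
\end{enumerate}
\end{thm}

\begin{proof}
Semisimplicity, multiplicities and the equality of submodules can be tested in the truncations $\OC^X$. We postpone the assertions on radicals and on the Andersen filtration to the end.

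\begin{caseone}
Let $\lam$ be regular. Take the algebra $A$ of Theorem \ref{soergel}, with minus the length as the function $\ell$ of Section \ref{pos}. Let $z$ be right multiplication by a regular dominant element $\varpi\in V$. Then $z_x=x\varpi$. If $x<y$ in the Bruhat order, then $z_x-z_y$ is a non-zero sum of simple roots with non-negative coefficients. So Theorem \ref{soergel} gives (A1)--(A5). By Theorem \ref{koszul} and Proposition \ref{ringel}, the algebra $A^\vee$ satisfies (A1)--(A5) too.

If $\lam$ is dominant, Lemma \ref{compare} identifies $\OC_T^X$ with the modules over $A\otimes_ST$, specialized in the direction $\gamma\circ\phi$. If $\lam$ is antidominant, $t$ sends a projective generator of $\OC_T^X$ to a full tilting module of the opposite dominant truncation. We then get the modules over $A^\vee\otimes_ST$, in the direction $-\gamma\circ\phi$. The form $\gamma\circ\phi$ is real and non-negative on the simple roots, so Theorem \ref{HR} applies in both situations. Thus the Jantzen filtration of $\Delta(x\cdot\lam)/J^\infty$ is its grading filtration. This proves (1).

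If $y\prec x$ are adjacent, then $d_{x,y}=q$. So the embedding $\Delta(y\cdot\lam)\subset\Delta(x\cdot\lam)$ is homogeneous of degree one. By uniqueness, every embedding of Verma modules is homogeneous, of degree the difference of the lengths. This proves (3). It also shows that the BGG resolution of $\Delta^I(x\cdot\lam)$ by the modules $\Delta(yx\cdot\lam)$, $y\in W_I$, is graded, with shifts $\ell(y)$. Together with Section \ref{defO} this gives the multiplicity formula in (2).
\end{caseone}

\begin{casetwo}
Let $\lam$ be singular, and choose $\tilde\lam$ as in Theorem \ref{fiebig}(1). Let $P$ be a projective generator of the singular truncation over $R$. By adjunction $\theta_{out}P$ is projective. So $\theta=\Hom(\theta_{out}P,\cdot)$ extends $\theta_{on}$ to an exact functor on the whole regular truncation, and $\theta$ commutes with base change. Adjunction also shows that $\theta\nabla_R(y\cdot\tilde\lam)$ has the $\Ext$ groups with standard modules which characterize $\nabla_R(y\cdot\lam)$. Therefore $\theta(\can)=r_y\,\can$ for some $r_y\in R$. The module $\theta L(y\cdot\tilde\lam)$ is $L(y\cdot\lam)$ if $r_y$ is a unit, and it is zero otherwise.

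The simple module $L(x\cdot\lam)$ occurs in $\theta\Delta(x\cdot\tilde\lam)$. The only $y\preceq x$ in $xW_\lam$ is $x$ itself, so $r_x$ is a unit. For any other $y\in xW_\lam$, the module $\Delta(y\cdot\tilde\lam)$ contains $L(x\cdot\tilde\lam)$ as a composition factor, while $L(x\cdot\lam)$ occurs only once in $\Delta(x\cdot\lam)$. Hence $\theta L(y\cdot\tilde\lam)=0$. As in Jantzen's translation principle \cite{J}, exactness now gives
$$\theta J^k\Delta(x\cdot\tilde\lam)=J^k\Delta(x\cdot\lam).$$
So (1), (3) and the multiplicity formula follow from Case 1.
\end{casetwo}

Finally let $\gamma$ be adapted to $I$. By Theorem \ref{koszul} and \eqref{cas}, the algebra of $\OC^{I,X}_T$ is a Casimir deformation, with $z$ the Casimir operator minus a constant. By (1) and Proposition \ref{rigid}(1), the Jantzen and radical filtrations agree in every truncation. This suffices also in the dominant case. There the image of $\rad^k$ in a Serre quotient contains the $k$-th radical formed in that quotient, and it is contained in the image of $J^k$ by (1). The assertion on the Andersen filtration follows from Corollary \ref{match}.
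\end{proof}

\subsection{Quantum groups}

Let $\g$ be the untwisted affinization of a simple Lie algebra $\g_0$ with lacing number $m$, and let $I$ be the set of simple roots of $\g_0$. Fix a negative rational number $\kappa$. Let $U_\xi$ be Lusztig's quantum group of $\g_0$ at $\xi=\exp(\pi i/m\kappa)$. Deforming $\xi$ to $\xi e^v$ defines the Jantzen filtration of a Weyl module $\Delta_\xi(\mu)$, and the Andersen filtration \cite{A} on the maps from it to an indecomposable tilting module $K_\xi(\nu)$.

The Kazhdan--Lusztig functor goes from finite length $\g_0[[s]]$-integrable modules of level $\kappa-h^\vee$, where $s$ is the loop variable, to finite-dimensional $U_\xi$-modules of type one. Call $\kappa$ \emph{good} if this functor is an equivalence of braided categories sending parabolic Verma modules to Weyl modules. By \cite[Theorem 38.1]{KL} and \cite{L}, this holds once the numerator of $\kappa$ exceeds, in absolute value, a bound depending only on $\g_0$.

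Write the dominant weights of a linkage class as $x\cdot\nu$. Here $\nu$ lies in the closed fundamental alcove for the integral affine Weyl group $W$, and $x$ is shortest in $W_Ix$ and longest in $xW_\nu$. The antispherical Kazhdan--Lusztig polynomials \cite{S1} are
$$n_{x,w}(q)=\sum_{y\in W_I}(-q)^{\ell(y)}q^{\ell(w)-\ell(yx)}P_{yx,w}(q^{-2}).$$

\begin{thm}\label{quantum}
Let $\kappa$ be good.
\begin{enumerate}
\item The Jantzen filtration of every Weyl module for $U_\xi$ is its radical filtration. In particular its layers are semisimple, with the multiplicities of Theorem \ref{main}(2).
\item The Andersen filtration on $\Hom(\Delta_\xi(x\cdot\nu),K_\xi(w\cdot\nu))$ satisfies
$$\sum_k\dim(E^k/E^{k+1})\,q^k=n_{x,w}(q).$$
\end{enumerate}
\end{thm}

\begin{proof}
Forgetting the degree derivation $d$ identifies the relevant block of $\OC^I$ with the corresponding part of the Kazhdan--Lusztig category \cite[Proposition 8.1]{S2}. Let $B$ be the basic algebra of a truncation. It has two deformations: the affine one $\BC$, with $\gamma$ the fundamental weight $\Lambda_0$, and the quantum one $\BC'$, which is a generalized $q$-Schur algebra over $T$.

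In $\BC$ let $z$ be the Casimir operator minus its constant eigenvalue. In $\BC'$ let $z'=\log(\vartheta/\vartheta_0)$, where $\vartheta$ is the ribbon element and $\vartheta_0$ is its eigenvalue modulo $v$. For both elements, the numbers $c$ attached to dominant weights $\mu_1,\mu_2$ are a fixed non-zero multiple of
$$(\mu_1,\mu_1+2\rho)-(\mu_2,\mu_2+2\rho).$$

We now compare $z$ and $z'$ modulo $v$. There the Casimir operator is $2\kappa(L_0+d)$, where $L_0$ is the Sugawara operator. So $z$ is a non-zero multiple of the logarithm of the unipotent part of the twist $e^{2\pi iL_0}$. Two twists for the same braiding differ by a monoidal automorphism of the identity functor. Such an automorphism is a scalar on each tensor product of two simple modules. It is therefore semisimple, because every indecomposable projective $U_\xi$-module is a summand of the Steinberg module tensored with a simple module. Hence $z'$ and $z$ are proportional modulo $v$, with a non-zero factor.

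After rescaling $z'$ and the parameter $v$ of $\BC'$, the two Casimir deformations have the same data. Now (1) follows from Theorem \ref{main}(2) and Proposition \ref{rigid}(2).

The Ringel duals of $\BC$ and $\BC'$ are Casimir deformations of the Ringel dual of $B$, again with the same data. If $K$ is the full tilting module, their left and right standard modules are $\Hom(\Delta_T(\mu),K)$ and $\Hom(K,\nabla_T(\mu))$. Their Jantzen filtrations are thus the Andersen filtrations.

On the affine side, $t$ identifies the Ringel dual with a truncation at positive level, where Theorem \ref{main}(2) applies. By Proposition \ref{rigid}(2), both Andersen filtrations equal the radical filtration over the Ringel dual of $B$. So they have the same layers. The map $\mu\mapsto\mu'$ matches our labelling with the one at positive level, up to the diagram automorphism $-w_I$, which preserves the polynomials. The formula of Theorem \ref{main}(2) for dominant $\lam$ is then $n_{x,w}(q)$.
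\end{proof}

At the critical level and for Kac--Moody algebras of indefinite type, we have only the comparison of the two filtrations in Theorem \ref{square}. We do not prove semisimplicity of the Jantzen layers there.

\end{document}
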